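# Constant-Round MST and Doubly Logarithmic Maximal Matching with One Large Machine

Claude

*Autonomous unpublished manuscript*

**Abstract.** The heterogeneous MPC model has many machines of strongly sublinear memory and one machine of near-linear memory. Fischer, Horowitz and Oshman gave algorithms in this model for minimum spanning tree in $O(\log\log d)$ rounds and for maximal matching in $O(\sqrt{\log d}\,\log\log d)$ rounds, where $d=m/n$. They asked whether one large machine suffices to match the bounds known when all machines are large. We answer this for both problems, with an exact minimum spanning forest in $O(1)$ rounds and a maximal matching in $O(\log\log d)$ rounds. The matching algorithm also runs in $O(\log\log n)$ passes over a dynamic graph stream in semi-streaming space, which is optimal.

## 1. Introduction

The input is a simple graph $G=(V,E)$ with $n$ vertices and $m$ edges. Put $d=\max\{4,m/n\}$. A word has $\Theta(\log n)$ bits, and an edge weight fits in $O(1)$ words.

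Fix a constant $\gamma\in(0,1)$. In the *heterogeneous MPC model* [FHO22], the edges are spread arbitrarily over *small machines* with $O(n^\gamma)$ words each and $O(m+n)$ words in total. There is also one *large machine*. In each synchronous round, a machine may send and receive as many words as it can store. The original definition gives the large machine $n\operatorname{polylog} n$ words. It also allows polylogarithmic overhead on the small machines, which we do not need.

### Previous results

**Minimum spanning forest (MSF).** The best bound we know of in this model is $O(\log\log d)$ rounds [FHO22]. That algorithm takes constant time on all graphs only if the large machine has $n^{1+\Omega(1)}$ memory. Constant rounds were known for connectivity and for $(1+\varepsilon)$-approximation [AGM12, FHO22]. They were known for exact MSF when *all* machines have linear memory [JN18, Now21].

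**Maximal matching.** The best bounds we know of are $O(\sqrt{\log d}\log\log d)$ rounds, and $O(1/f)$ rounds when the large machine has $n^{1+f}$ memory [FHO22]. When all machines have linear memory, $O(\log\log\Delta)$ rounds suffice, where $\Delta$ is the maximum degree [BHH19].

**Dynamic streams.** Here the graph is given by a stream of edge insertions and deletions, and *semi-streaming space* means $n\operatorname{polylog} n$ bits. The best bound we know of for maximal matching is $O(\log n/\log\log n)$ passes [LMSV11, AGM12]. Assadi, Behnezhad, Konrad, Naidu and Sundaresan [ABKNS24] find an *approximately maximum* matching, not necessarily maximal, in $O(\log\log n)$ passes. They also prove that every randomized semi-streaming $O(1)$-approximation needs $\Omega(\log\log n)$ passes.

### New results

"With high probability" (w.h.p.) means with probability at least $1-n^{-C}$, for any prescribed constant $C$.

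**Theorem 1.** *The exact minimum spanning forest can be computed in $O(1)$ rounds of heterogeneous MPC, w.h.p., with a large machine of only $O(n)$ words. The output is always correct.*

**Theorem 2.** *Let $\sigma\ge\ln^2 n$. With a large machine of $O(n\sigma)$ words, a maximal matching can be computed w.h.p. in*
$$O\!\left(\log\Big(2+\frac{\log d}{\log\sigma}\Big)\right)$$
*rounds of heterogeneous MPC. The same bound holds for the number of passes over a dynamic stream, using $n\sigma\operatorname{polylog} n$ bits.*

| Problem | Large machine or stream memory | Previous | This paper |
|---|---|---|---|
| Exact MSF | near-linear | $O(\log\log d)$ | $O(1)$ |
| Maximal matching | near-linear | $O(\sqrt{\log d}\log\log d)$ | $O(\log\log d)$ |
| Maximal matching | $\tilde O(n^{1+f})$, $f\le 1/2$ | $O(1/f)$ | $O(\log(1/f))$ |
| Maximal matching, dynamic stream | near-linear | $O(\log n/\log\log n)$ | $O(\log\log n)$ |

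These theorems answer the question about MST and maximal matching in the conclusion of [FHO22]. A maximal matching is a 2-approximation, so Theorem 2 and the lower bound of [ABKNS24] also give the following.

**Corollary 3.** *The randomized pass complexity of maximal matching in dynamic streams with semi-streaming space is $\Theta(\log\log n)$.*

### Ideas and credit

For MSF, we group edges by their *rank* in the weight-sorted adjacency lists of their endpoints. Within a group, endpoints can be moved to a small set of representatives without first solving the groups of lower rank. All groups can therefore be sparsified at once, at geometrically decreasing cost to the large machine. This is a weighted counterpart of the degree classes used for connectivity in [JN18, Now21] and for spanners in [FHO22]. Within a group we use one multi-edge Borůvka step [LPPP05] and the sampling argument of Karger, Klein and Tarjan [KKT95].

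For matching, we reduce the average degree polynomially in $O(1)$ rounds. We first obtain a fractional matching from a damped matrix-scaling equation. The equation is contractive, so it can be solved accurately from *one* random induced subgraph. (Vertex sampling for MPC matching goes back to [CŁM+18].) We then show that $O(\log n)$ samples per vertex suffice to round it with polynomially small loss.

The rounding proof counts violators of Hall's condition. Goel, Kapralov and Khanna [GKK09] analysed such violators for sampling by edge strengths, and they are also counted for stochastic matching in [SMM26]. Our count uses random fingerprints in the style of Sapozhenko's container method.

## 2. Preliminaries

We assume that $n$ is sufficiently large, and $c$ denotes a sufficiently large constant. We have not optimized constants or exponents.

We use this form of the Chernoff bound. If $X$ is a sum of independent variables in $[0,\beta]$, $\mathbb EX\le M$ and $0<\varepsilon\le1$, then
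$$\Pr[\,|X-\mathbb EX|\ge\varepsilon M\,]\le 2\exp\!\big(-\varepsilon^2M/(3\beta)\big).\tag{1}$$

The small machines can sort and compute prefix sums in $O(1)$ rounds and linear total space [GSZ11]. Standard consequences, with the same bounds, are:

- ranking and aggregating the records that share a key;
- removing duplicates;
- answering a batch of lookups or predecessor queries in a distributed table.

The large machine can read or write a distributed table that fits in its memory in $O(1)$ rounds.

## 3. Minimum spanning forest

Break ties by edge identifiers, so that all weights are distinct. Recall the cycle property: an edge lies outside the MSF if and only if its endpoints are joined by a path of lighter edges. When we move or contract endpoints, an edge keeps its identity and its weight. To *simplify* a multigraph means to delete loops, keep only the lightest edge of each parallel class, and delete isolated vertices.

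Let $\operatorname{rank}_v(e)$ be the position of $e$ among the edges at $v$, in increasing order of weight and starting from 1. For $e=uv$, put
$$r(e)=\min\{\operatorname{rank}_u(e),\operatorname{rank}_v(e)\}.$$
For each $t\in\{1,2,4,\dots\}$ with $t^5\le n$, let
$$E_t=\{e: t^5\le r(e)<(2t)^5\}.$$
These sets partition $E$. Charging each edge to an endpoint that attains the minimum gives
$$|E_t|\le 32t^5n.\tag{2}$$

The next three steps run for all $t$ in parallel. They reduce $E_t$ to $O(n/t)$ edges without discarding an edge of $\operatorname{MSF}(G)$.

### Step A: move endpoints to representatives

Let $V_t$ be the set of endpoints of $E_t$. Every $v\in V_t$ has degree at least $t^5$ in $G$. Let the list $L_t(v)$ consist of $v$ and the other endpoints of its $t^5-1$ lightest edges in $G$. Thus $|L_t(v)|=t^5$.

Let $Q_t$ be the set of vertices that occur in more than $t^9$ of these lists. Form $R_t$ by taking each vertex that occurs in a list independently with probability $t^{-4}$. For $v\in V_t$, let $\varphi_t(v)$ be the vertex of least identifier in $L_t(v)\cap(Q_t\cup R_t)$. If this set is empty, let $\varphi_t(v)=v$.

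Replace each $uv\in E_t$ by $\varphi_t(u)\varphi_t(v)$ and simplify. Call the result $G_t$.

**Lemma 4.** *Always $\operatorname{MSF}(G)\cap E_t\subseteq\operatorname{MSF}(G_t)$.*

*Proof.* Let $x$ be an endpoint of some $f\in E_t$. Either $\varphi_t(x)=x$, or $x\varphi_t(x)$ is an edge of $G$ whose rank at $x$ is less than $t^5\le\operatorname{rank}_x(f)$. In the second case that edge is lighter than $f$.

Suppose $e=uv\in E_t$ is not in $\operatorname{MSF}(G_t)$. Then $\varphi_t(u)$ and $\varphi_t(v)$ are equal, or are joined in $G_t$ by a path of edges lighter than $e$. This also covers the case that simplification deleted $e$.

Replace each edge of this path, originally $f=xy$, by the walk $\varphi_t(x),x,y,\varphi_t(y)$ in $G$, omitting trivial steps. Then attach $u$ and $v$ to $\varphi_t(u)$ and $\varphi_t(v)$. By the first paragraph, every edge of the resulting walk from $u$ to $v$ is lighter than $e$. Hence $e\notin\operatorname{MSF}(G)$. ∎

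**Lemma 5.** *W.h.p., $G_t$ has at most $9n/t^4$ vertices.*

*Proof.* The lists have total length at most $nt^5$, so $|Q_t|\le n/t^4$. Since $n/t^4\ge n^{1/5}$, (1) gives $|R_t|\le2n/t^4$ w.h.p.

Let $Y$ be the number of lists disjoint from $Q_t\cup R_t$. Then
$$\mathbb EY\le n(1-t^{-4})^{t^5}\le ne^{-t}\le5n/t^4.$$
If $t>\ln^2n$, then $Y=0$ w.h.p. by Markov's inequality.

Otherwise, note that the coin of a vertex in $Q_t$ does not affect $Y$, and any other coin changes $Y$ by at most $t^9$. McDiarmid's bounded-differences inequality gives
$$\Pr[Y>6n/t^4]\le\exp(-2n/t^{26})=n^{-\omega(1)}.$$
The image of $\varphi_t$ has size at most $|Q_t|+|R_t|+Y$. ∎

### Step B: one multi-edge Borůvka step

Each vertex of $G_t$ sends its $t^3$ lightest edges to the large machine, or all its edges if it has fewer. The large machine starts with the empty forest $B_t$ on $V(G_t)$ and repeats the following rule while it applies:

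> If a component $C$ has $|C|\le t^3$ and some received edge leaves $C$, add the lightest received edge leaving $C$.

The small machines then contract the components of $B_t$ in $G_t$ and simplify. Call the result $G_t'$.

**Lemma 6.** *Always $\operatorname{MSF}(G_t)=B_t\cup\operatorname{MSF}(G'_t)$. If the bound of Lemma 5 holds, then at most $9n/t$ edges are sent, and $G_t'$ has at most $N_t:=9n/t^7$ vertices.*

*Proof.* Let $|C|\le t^3$, and let $xy$, with $x\in C$, be the lightest edge of $G_t$ leaving $C$. Every lighter edge at $x$ ends in $C$. Since $G_t$ is simple, there are at most $t^3-1$ such edges, so $xy$ was sent.

Every added edge is therefore the lightest edge across a cut of $G_t$. This gives $B_t\subseteq\operatorname{MSF}(G_t)$ and the first claim. It also shows that, at termination, every component with an outgoing edge has more than $t^3$ vertices. Both counts now follow from Lemma 5. ∎

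### Step C: sample and filter

Send each edge of $G'_t$ to the large machine independently with probability $p=t^{-6}$. Let $F_t$ be the MSF of the sample. Call an edge of $G'_t$ *light* unless its endpoints are joined in $F_t$ by a path of strictly lighter edges. All edges of $\operatorname{MSF}(G'_t)$ are light. Send the light edges to the large machine.

**Lemma 7.** *W.h.p., Step C sends $O(n/t)$ edges.*

*Proof.* Condition on $G'_t$ having at most $N_t$ vertices. By (1) and (2), the sample has at most $64n/t$ edges w.h.p.

If $N_t\le n^{1/4}$, then the simple graph $G_t'$ has at most $\sqrt n\le n/t$ edges, and we are done.

Otherwise, expose the coins in increasing order of weight, as in [KKT95]. An edge is light exactly when the lighter sampled edges do not connect its endpoints. This is determined before its own coin is exposed. Each sampled light edge joins $F_t$, so fewer than $N_t$ light edges are sampled. For $\ell=\lceil18n/t\rceil$ we have $\ell p\ge2N_t$, and hence
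$$\Pr[\text{at least }\ell\text{ edges are light}]\le\Pr[\operatorname{Bin}(\ell,p)<N_t]\le e^{-\Omega(N_t)}=n^{-\omega(1)}.\qquad∎$$

### Proof of Theorem 1

The large machine takes all the forests $B_t$ and all the light edges, restores their original endpoints, and outputs the MSF of this subgraph of $G$. By Lemmas 4 and 6, this subgraph contains $\operatorname{MSF}(G)$ for every outcome of the coins. The output is therefore $\operatorname{MSF}(G)$.

By Lemmas 5–7 and a union bound over $t$, the large machine receives $\sum_tO(n/t)=O(n)$ edges w.h.p. The small machines count each batch before sending it, and restart the algorithm if it is too large. It remains to implement the steps for all $t$ together.

*Step A.* Sorting gives the ranks, and hence the sets $E_t$ and $V_t$. The total length of all lists is at most
$$\sum_v\ \sum_{t:\,t^5\le\deg v}t^5\le\sum_v2\deg v=4m.$$
Allocate space for the lists by prefix sums, and fill each slot by looking up a (vertex, rank) pair. The sets $Q_t,R_t$, the maps $\varphi_t$ and the graphs $G_t$ then require a constant number of aggregations and lookups on $O(m)$ records. The large machine is not used.

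*Step B.* Sorting selects the edges to send. The large machine writes back the component labels, which take $\sum_tO(n/t^4)=O(n)$ words. The edges look up their labels.

*Step C.* The large machine builds the Kruskal merge tree of each $F_t$. Its leaves are the vertices of $G_t'$, and each merge is an internal node labelled by the weight of the merging edge. A root labelled $+\infty$ joins the components. An edge $xy$ is light exactly when its weight is at most the label of the lowest common ancestor of $x$ and $y$.

A rooted tree has a linear-size data structure that answers lowest-common-ancestor queries with $O(1)$ memory probes [HT84]. The large machine writes these structures, $O(n)$ words in total, to the small machines. All edges then run their queries simultaneously, using one batch of lookups per probe.

Each step takes $O(1)$ rounds and $O(m+n)$ total words. ∎

## 4. Maximal matching

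### 4.1 A query interface

We describe the algorithm from the viewpoint of a coordinator, which is either the large machine or the streaming algorithm.

A *query* specifies a vector $z\in\{0,1,\dots,n\}^V$ and integers $k_v\ge0$. For each vertex $v$ it returns:

- the sum $\sum_{u\in N_G(v)}z_u$;
- if this sum is positive, $k_v$ random neighbours of $v$, where $u$ is drawn with probability proportional to $z_u$.

All draws are independent. The *cost* of the query is $n+\sum_vk_v$.

**Lemma 8.** *A query of cost $s\le\operatorname{poly}(n)$ can be answered in $O(1)$ MPC rounds, using $O(s)$ words on the large machine and $O(m+s)$ words on the small machines. It can also be answered in one pass over a dynamic stream with $s\operatorname{polylog} n$ bits, up to total variation error $n^{-c}$.*

*Proof.* In MPC, each directed edge $(v,u)$ looks up $z_u$, and we compute prefix sums within each adjacency list. A draw for $v$ is a uniformly random integer between 1 and the total for $v$. One batch of predecessor queries locates all draws among the prefix sums.

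In a stream, the sums are counters. For the draws we use $\ell_0$-samplers [JST11]. For vectors of polynomial dimension, these are linear sketches of $\operatorname{polylog} n$ bits that return a uniform element of the support, up to any prescribed inverse-polynomial error. For each draw for $v$, run an independent sampler on the indicator vector of
$$\{(u,i):u\in N_G(v),\ 1\le i\le z_u\},$$
and report the first coordinate of its output. ∎

The coordinator maintains a matching and only ever adds edges to it. The *residual graph* $H$ has vertex set $V$ and consists of the edges whose endpoints are both unmatched. We query $H$ by setting $z_u=0$ for matched $u$ and ignoring the answers at matched vertices. From now on, $N(v)$ and $\deg(v)$ refer to $H$.

The next lemma is a standard form of filtering [LMSV11, FHO22].

**Lemma 9 (trimming).** *Suppose $H$ has at most $nD$ edges, and let $\tau>0$. Two queries of cost $O(n+n(D/\tau)\log n)$ suffice to extend the matching so that, w.h.p., the residual maximum degree is at most $\tau$.*

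*Proof.* Query the degrees. Then draw $k_v=\lceil c\deg(v)\ln n/\tau\rceil$ uniform neighbours of each $v$. Scan the vertices in a fixed order. If $v$ is unmatched and one of its draws is unmatched, match $v$ to such a draw.

The draws of $v$ are independent of everything before its turn. Suppose that at its turn $v$ is unmatched and has more than $\tau$ unmatched neighbours. Then it stays unmatched with probability at most $(1-\tau/\deg(v))^{k_v}\le n^{-c}$. The number of unmatched neighbours never increases, so a union bound finishes the proof. ∎

In Sections 4.2–4.4, $h\ge\ln^2n$ is an integer with $h^{24}\le n$, and
$$\theta=1/h,\qquad D=\theta^{-24},\qquad\lambda=\theta^{21}.$$
In particular, $e^{-\Omega(1/\theta)}=n^{-\omega(1)}$.

### 4.2 Vertex weights from one induced subgraph

For $z\in[0,1]^V$, define
$$\Phi_v(z)=1+\lambda\sum_{u\in N(v)}z_u.$$

**Lemma 10.** *Suppose $H$ has maximum degree at most $D$. W.h.p., two queries of cost $O(n\log n)$ yield a vector $b\in\{1/n,2/n,\dots,1\}^V$ such that*
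$$1-\theta\le b_v\Phi_v(b)\le1+\theta\qquad\text{for every }v.\tag{3}$$

*Proof.* Put
$$q=\theta^{12}=D^{-1/2},\qquad K=\lambda D=\theta^{-3},\qquad \eta=\theta^4/24.$$
By Brouwer's theorem, the map $z\mapsto(1/\Phi_v(z))_v$ has a fixed point $a\in[0,1]^V$. It is positive and satisfies $a_v\Phi_v(a)=1$. We fix $a$ before any sampling and use it only in the analysis.

*Sampling.* The coordinator puts each vertex in a set $U$ independently with probability $q$. For every $v\in V$, define
$$\Psi_v(z)=1+\frac\lambda q\sum_{u\in N(v)\cap U}z_u.$$
This depends only on the coordinates of $z$ in $U$. By (1), the following hold w.h.p.:

1. $|U|\le2qn$.
2. Every vertex has at most $2qD=2\sqrt D$ neighbours in $U$.
3. $|\ln\Psi_v(a)-\ln\Phi_v(a)|\le\eta$ for every $v$.

For item 3, apply (1) to $\Psi_v(a)-1$, whose mean is $\Phi_v(a)-1$. Take $M=\Phi_v(a)\ge1$, $\varepsilon=\eta/2$ and $\beta=\lambda/q=\theta^9$. The exponent is then $-\Omega(1/\theta)$. Assume items 1–3 from now on.

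The first query draws $\lceil c\sqrt D\ln n\rceil$ uniform neighbours in $U$ for each $v\in U$. By item 1 its cost is $O(n\log n)$. By item 2 it misses any given edge of $H[U]$ with probability at most $n^{-c/2}$. So w.h.p. the coordinator learns $H[U]$.

*Contraction.* By item 2, $1\le\Psi_v(z)\le1+2K\le3K$ whenever the coordinates of $z$ lie in $[0,1]$. We claim that for all $y,z\in(0,1]^U$ and all $v\in V$,
$$|\ln\Psi_v(y)-\ln\Psi_v(z)|\le\Big(1-\frac1{3K}\Big)\max_{u\in U}|\ln y_u-\ln z_u|.\tag{4}$$
Indeed, let $\rho$ be the maximum on the right, and set $z_u(s)=z_u^{1-s}y_u^s$ for $0\le s\le1$. Then
$$\Big|\frac{d}{ds}\ln\Psi_v(z(s))\Big|\le\rho\,\frac{\Psi_v(z(s))-1}{\Psi_v(z(s))}\le\rho\Big(1-\frac1{3K}\Big).$$
Integrating over $s$ gives (4).

*Computing $b$.* Define $T_v(z)=\lceil n/\Psi_v(z)\rceil/n$. This lies in $\{1/n,\dots,1\}$, and
$$0\le\ln\big(T_v(z)\Psi_v(z)\big)\le 3K/n.$$
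Starting from the all-ones vector on $U$, the coordinator iterates $z\mapsto(T_v(z))_{v\in U}$. This uses only $H[U]$ and needs no queries.

Let $\rho_i$ be the largest absolute change in the logarithm of a coordinate during iteration $i$. Then $\rho_1\le\ln(3K)$, and (4) gives
$$\rho_{i+1}\le\Big(1-\frac1{3K}\Big)\rho_i+\frac{3K}n.$$
Hence $\rho_i\le10K^2/n$ for some $i=O(K\log n)$. Define $b$ on $U$ to be the input to that iteration. Then $|\ln(b_v\Psi_v(b))|\le13K^2/n$ for $v\in U$. This is at most $\eta$, because $n\theta^{10}\ge n^{14/24}$.

The second query uses the vector equal to $nb$ on $U$ and zero elsewhere. It yields $\Psi_v(b)$ for every $v$. Set $b_v=T_v(b)$ for $v\notin U$. Now
$$|\ln(b_v\Psi_v(b))|\le\eta\qquad\text{for every }v\in V.\tag{5}$$

*Accuracy.* Let $\delta=\max_v|\ln b_v-\ln a_v|$. Since $a_v\Phi_v(a)=1$,
$$\ln\frac{b_v}{a_v}=\ln\big(b_v\Psi_v(b)\big)+\ln\frac{\Psi_v(a)}{\Psi_v(b)}+\ln\frac{\Phi_v(a)}{\Psi_v(a)}.$$
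Bounding the three terms by (5), (4) and item 3 gives $\delta\le2\eta+(1-\frac1{3K})\delta$. Thus $\delta\le6K\eta=\theta/4$.

So $b_v$ and $\Phi_v(b)$ are within a factor $e^{\theta/4}$ of $a_v$ and $\Phi_v(a)$, respectively. Their product lies in $[e^{-\theta/2},e^{\theta/2}]$, which proves (3). ∎

### 4.3 A sampling lemma for saturating matchings

For a matrix $P$, write $P(X,Y)$ for the sum of its entries over $X\times Y$. In the next lemma the number of draws does not depend on $\theta$. This is what keeps the rounding within near-linear memory.

**Lemma 11.** *Let $A$ and $B$ be disjoint sets of size at most $n$. Let $P:A\times B\to[0,\theta^2]$ have all row sums equal to $1$ and all column sums at most $1-\theta$. Each $v\in A$ independently draws $k=\lceil c\ln n\rceil$ elements of $B$ from $P(v,\cdot)$. Then, w.h.p., the drawn pairs contain a matching that covers $A$.*

*Proof.* Call $(X,Y)$ a *deficient pair* if $X\subseteq A$, $Y\subseteq B$ and $|Y|<|X|$. Define its *escape weight* as
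$$w=P(X,B\setminus Y)=|X|-P(X,Y).$$
By Hall's theorem, if the desired matching does not exist, then for some deficient pair all draws of $X$ land in $Y$. For a fixed pair, this has probability
$$\prod_{v\in X}\big(1-P(v,B\setminus Y)\big)^k\le e^{-kw}.$$

The column bound gives $w\ge|X|-(1-\theta)|Y|$, and therefore
$$w\ge\max\{1,\theta|X|\}.\tag{6}$$
It also gives
$$P(A\setminus X,Y)\le\sum_{y\in Y}\big(1-P(X,y)\big)=|Y|-P(X,Y)\le w,\tag{7}$$
where every summand is nonnegative. We now show that a deficient pair can be encoded by $O(w)$ elements.

*A fingerprint of $X$.* Choose $T\subseteq X$ by keeping each element independently with probability $\theta$. By Markov's inequality and (6), $|T|\le2w$ with probability at least $1/2$.

For each $y\in B$, the quantity $P(T,y)/\theta$ is a sum of independent variables in $[0,\theta]$, with mean $P(X,y)\le1$. By (1), it deviates from its mean by more than $1/4$ with probability at most $2e^{-1/(48\theta)}=o(1/n)$. Hence there exists $T\subseteq X$ with
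$$|T|\le2w,\qquad |P(T,y)/\theta-P(X,y)|\le1/4\quad\text{for all }y\in B.$$

*Recovering $Y$.* The set $T$ determines $Y'=\{y\in B:P(T,y)\ge\theta/2\}$.

- Each $y\in Y'\setminus Y$ has $P(X,y)\ge1/4$. By the definition of $w$, there are at most $4w$ such elements.
- Each $y\in Y\setminus Y'$ has $P(X,y)\le3/4$. By (7), there are at most $4w$ such elements.

*Recovering $X$.* The set $Y$ determines $X'=\{v\in A:P(v,Y)\ge1/2\}$.

- Each $v\in X\setminus X'$ has $P(v,B\setminus Y)>1/2$. By the definition of $w$, there are at most $2w$ such elements.
- Each $v\in X'\setminus X$ contributes at least $1/2$ to $P(A\setminus X,Y)$. By (7), there are at most $2w$ such elements.

Thus $(X,Y)$ is determined by the three sets $T$, $Y\triangle Y'$ and $X\triangle X'$. Their sizes are at most $2w$, $8w$ and $4w$.

For an integer $j\ge1$, a pair with $j\le w<j+1$ has $w\le 2j$. There are therefore at most $(n+1)^{28j}$ such deficient pairs. By (6), these ranges cover all deficient pairs. The failure probability is at most
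$$\sum_{j\ge1}(n+1)^{28j}e^{-kj}\le n^{29-c}.\qquad∎$$

### 4.4 Polynomial reduction of the number of edges

**Lemma 12.** *Suppose $H$ has maximum degree at most $D=h^{24}$. W.h.p., $O(1)$ queries of cost $O(n\log n)$ suffice to extend the matching so that at most $13nh^{23}$ residual edges remain.*

*Proof.* Compute $b$ by Lemma 10 and condition on (3). Give each edge $uv$ of $H$ the weight $x_{uv}=\lambda b_ub_v\le\lambda$, and give non-edges weight zero. These weights are never stored. Write $x(v,S)=\sum_{u\in S}x_{vu}$, and let
$$W=\{v:b_v<\theta\}.$$
Since $x(v,V)=b_v\Phi_v(b)-b_v$, (3) gives
$$x(v,V)\le1+\theta\ \text{ for all }v,\qquad x(v,V)\ge1-2\theta\ \text{ for }v\in W.\tag{8}$$

Partition $V$ into $S_1$ and $S_2$ by independent fair coins. Independently, put each vertex into an exempt set $Z$ with probability $6\theta$. Let $A_i=(W\cap S_i)\setminus Z$.

By (1), $|Z|\le12\theta n$ w.h.p. Next apply (1) with $\beta=\lambda$, $M=2$ and $\varepsilon=\theta/4$. W.h.p., every sum $x(v,S_i)$ and $x(u,A_i)$ is within $\theta/2$ of its mean. By (8), for $i=1,2$ we then have
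$$x(v,S_i)\ge\frac{1-3\theta}2\qquad(v\in W),$$
$$x(u,A_i)\le\frac{(1-6\theta)(1+\theta)+\theta}{2}\le\frac{1-4\theta}2\qquad(u\in V).$$

For $v\in A_1$ and $u\in S_2$, define $P(v,u)=x_{vu}/x(v,S_2)$. The rows of $P$ sum to 1. Its entries are at most $3\lambda\le\theta^2$. Its column sums are at most $(1-4\theta)/(1-3\theta)\le1-\theta$.

A draw from $P(v,\cdot)$ is a neighbour $u\in S_2$ chosen with probability proportional to $b_u$. So one query of cost $O(n\log n)$ supplies the draws for Lemma 11. W.h.p. the coordinator finds among them a matching of $A_1$ into $S_2$. In the same way it finds a matching of $A_2$ into $S_1$.

The Mendelsohn–Dulmage theorem [MD58] states the following. If, in a bipartite graph, one matching covers a set on the first side and another covers a set on the second side, then their union contains a matching that covers both sets. The coordinator adds such a matching, which covers $A_1\cup A_2=W\setminus Z$.

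Every remaining residual edge either meets $Z$ or has both endpoints outside $W$. At most $|Z|D\le12\theta nD$ edges meet $Z$. An edge with both endpoints outside $W$ has weight at least $\lambda\theta^2=1/(\theta D)$. By (8), the total edge weight is at most $n$, so there are at most $\theta nD$ such edges. Altogether at most $13\theta nD=13nh^{23}$ edges remain. ∎

### 4.5 Proof of Theorem 2

We may assume $\sigma\le n$. Start with the empty matching and repeat the following phase.

1. Query the residual degrees and set $h=\lceil(|E(H)|/n)^{1/24}\rceil$. If $h\le\sigma$, leave the loop.
2. Apply Lemma 9 with $D=\tau=h^{24}$.
3. Apply Lemma 12.

Whenever steps 2 and 3 run, $h>\sigma\ge\ln^2n$. Since $h$ is then large, $h^{24}\le2|E(H)|/n\le n$. So the assumptions of Sections 4.2–4.4 hold.

A phase uses $O(1)$ queries of cost $O(n\log n)$. W.h.p., the next value of $h$ is at most
$$\big\lceil(13h^{23})^{1/24}\big\rceil\le h^{0.99}.$$
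Initially $h\le d$. The loop therefore ends after $O(\log(2+\log d/\log\sigma))$ phases.

At that point $|E(H)|\le n\sigma^{24}$. Put $D_i=\sigma^{24-i/2}$. For $i=0,1,\dots,48$, apply Lemma 9 with $D=D_i$ and $\tau=D_{i+1}$. Each application has cost $O(n\sqrt\sigma\log n)=O(n\sigma)$. The final residual degree is at most $D_{49}=\sigma^{-1/2}<1$, so the matching is maximal. A union bound over all steps gives success w.h.p.

The coordinator needs only $O(n\sigma)$ words, and every query has cost $O(n\sigma)$. Lemma 8 now gives the streaming algorithm.

In MPC, if $m\le n\sigma$, send the whole graph to the large machine. Otherwise Lemma 8 implements each query in $O(1)$ rounds, with $O(m+n\sigma)=O(m)$ words on the small machines. ∎
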